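\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bJ}{\bar{J}}
\newcommand{\bY}{\bar{Y}}
\newcommand{\bZ}{\bar{Z}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\conv}{\mathrm{conv}}
\newcommand{\Frac}{\mathrm{Frac}}
\newcommand{\ch}{\mathrm{ch}\,}

\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
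\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Flat Connections over Nonorientable Surfaces\\ and the Langlands Dual Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be a compact connected Lie group. The elements of order at most two in the regular centralizer of its Langlands dual group form a Lagrangian subvariety. We show that the equivariant cohomology of the space of flat $K$-connections over a closed nonorientable surface is the coherent cohomology of an explicit bundle of logarithmic forms on a partial compactification of this Lagrangian. This holds for every $K$ and every genus, as an isomorphism of modules over $H^*(BK;\C)$. We deduce closed formulas for $Sp(2)$ and $G_2$, and an elementary model for the Klein bottle and any $K$.
\end{abstract}

\section{Introduction}

Let $K$ be a compact connected Lie group and $\Sigma$ a closed connected surface. Holonomy identifies the gauge equivariant cohomology of the flat $K$-connections on $\Sigma$, summed over topological types, with $H^*_K(\Hom(\pi_1\Sigma,K))$. For orientable $\Sigma$, Atiyah and Bott \cite{AB} proved that the Yang-Mills stratification is equivariantly perfect. This gives a recursion for the Betti numbers, which Laumon and Rapoport \cite{LR} solved for all $K$.

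From now on $\Sigma$ is the connected sum of $m=g+1$ projective planes, $\chi=1-g$ is its Euler characteristic, and
$$X=\Hom(\pi_1\Sigma,K)=\{(x_1,\dots,x_m)\in K^m\mid x_1^2\cdots x_m^2=1\}.$$
Ho and Liu \cite{HL1} constructed the Yang-Mills stratification in this setting. With a view to computing $H^*_K(X)$ rationally, Ho, Liu and Ramras \cite{HLR} proved orientability of its normal bundles for $U(n)$ and $SU(n)$ (with $n\le 3$ on the Klein bottle). The stratification is not perfect. For $n\le 3$ it is antiperfect, and this determines the Betti numbers \cite{B1,HL2,B2}, but antiperfection fails for $n\geq 4$ \cite{B2}. For some other groups Baird \cite{B3} obtained conjectural formulas by GKM methods. In general the obstacle is that the connecting maps between strata are neither zero nor as large as possible.

In this paper we describe $H^*_K(X)$ for every $K$ in terms of the Langlands dual group $G^\vee$. Cohomology has complex coefficients. Let $\ft$ be the Lie algebra of a maximal torus, $W$ the Weyl group, and $\fc=\ft_\C/W=\mathrm{Spec}\,H^*(BK)$. Identify $\fc$ with a Kostant slice for $G^\vee$, and let $J\subset G^\vee\times\fc$ be the family of centralizers. It is a commutative group scheme over $\fc$. Let $Y\subset J$ be the kernel of squaring. Its components are indexed by the $W$-orbits of elements $s$ of the dual torus with $s^2=1$, and they are
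\begin{equation}\label{eq:Ys}
Y_s=\Bigl(\ft_\C\setminus\bigcup_{\alpha^\vee(s)=-1}\ker\alpha\Bigr)\Big/W_s ,
\end{equation}
where $\alpha$ runs over roots and $W_s$ is the stabilizer of $s$. For $K=U(n)$, $Y$ is the space of pairs of coprime monic polynomials whose degrees add up to $n$.

Let $\bY$ be the closure of $Y$ in $\overline{G^\vee}\times\fc$, where $\overline{G^\vee}$ is a toroidal compactification chosen as in Section \ref{sec:compact}. It is smooth, it is projective over $\fc$, and $D_Y=\bY\setminus Y$ is a normal crossing divisor. Let $\kappa$ be the sum of $D_Y$ and the ramification divisor of $\bY\to\fc$, and put
$$\cW^p=\Lambda^p\bigl(\Omega^1_{\bY}(\log D_Y)^{\oplus g}\bigr)\otimes\cO_{\bY}\bigl(\lceil \tfrac{\chi}{2}\kappa\rceil-D_Y\bigr).$$
Scaling $\ft_\C$ gives a $\C^\times$-action on these objects. A subscript $j$ denotes the part of weight $j$, where linear functions on $\ft_\C$ have weight one. We prove:

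\begin{thm}\label{thm:main}
For every compact connected $K$ and every $g\geq 0$ there are isomorphisms
$$H^n_K(\Hom(\pi_1\Sigma,K))\;\cong\;\bigoplus_{i-p+2j=n}H^i(\bY,\cW^p)_j ,$$
which together form an isomorphism of $H^*(BK)$-modules.
\end{thm}

Thus $H^*_K(X)$ has one summand for each conjugacy class of elements of order at most two in $G^\vee$. Since $\bY\to\fc$ is generically finite, the torsion submodule is the direct summand formed by the terms with $i>0$. The theorem makes the determination of $H^*_K(X)$ a finite problem in commutative algebra. We do not claim a closed formula for the Betti numbers in arbitrary rank. In small rank they can be read off. One recovers the formulas of \cite{B1,HL2,B2}, and also obtains:

\begin{cor}\label{cor:two}
For $K=G_2$ and $K=Sp(2)$, the module $H^*_K(X)$ is free, with Poincar\'e series
\begin{align*}
P_t^{G_2}(X)&=\frac{(1+t^3)^g(1+t^{11})^g}{(1-t^4)(1-t^{12})}+\frac{t^{6g}(1+t)^{2g}}{(1-t^4)^2},\\
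P_t^{Sp(2)}(X)&=\frac{(1+t^3)^g\bigl((1+t^7)^g+t^{8\lceil g/2\rceil-g}(1+t)^g\bigr)}{(1-t^4)(1-t^8)}+\frac{t^{4\lceil g/2\rceil+2g}(1+t)^{2g}}{(1-t^4)^2}.
\end{align*}
\end{cor}

To prove Theorem \ref{thm:main} we cut $\Sigma$ into a sphere with $m$ holes and $m$ M\"obius bands. We attach to each boundary holonomy a vector bundle on a compactification $\bJ$ of $J$. The flat connections on the sphere are then described by the tensor product of these bundles (Theorem \ref{thm:sphere}). Integrating over the holonomy of a M\"obius band gives a resolution of a line bundle on $\bY$ (Theorem \ref{thm:cap}). The bundles $\cW^p$ come from the $m$-fold self-intersection of $\bY$.

Several ideas are taken from earlier work. The description of $J$ by loop group homology is due to Bezrukavnikov, Finkelberg and Mirkovi\'c \cite{BFM}. Teleman \cite{Te} explained its role in two-dimensional gauge theory, and B\u{a}libanu \cite{Ba} compactified it for adjoint $G^\vee$. When $K$ is a torus, our dictionary is the coherent-constructible correspondence of Bondal and of \cite{FLTZ}, and the resolution is of the kind found in \cite{HHL}. Convolution and a splitting by characters of order two appear in Baird's GKM model \cite{B3}. Vogel \cite{Vo} treated $SU(2)$ using the direct image under the squaring map.

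\section{Preliminaries}

Let $G=K_\C$, and let $T=\ft/\Lambda$ be a maximal torus of $K$, with quotient map $\exp$. Let $r$ be the rank, $l$ the semisimple rank, $N$ the number of positive roots, $\Delta$ their product, and $\nu_0$ the sum of the positive coroots. Let $\fa\subset\ft$ be the closed fundamental alcove. The Lie algebra of the center of a Levi subgroup $L$ is $\fz_L\subset\ft$.

Put $S=\C[\ft_\C]$, and let $S_m$ be its $m$-fold tensor power over $S^W$. The symbol $\{k\}$ raises weights by $k$. We give $H^{2j}$ weight $j$ and write $\ch$ for the Hilbert series in a variable $q$. For $\ba\in\ft^m$ and $\bw\in W^m$ we write $\bw\ba=\sum w_ia_i$ and $\ell(\bw)=\sum\ell(w_i)$.

\subsection{The regular centralizer}

Let $\Gr=G((z))/G[[z]]$, $A=H^T_*(\Gr)$ and $R=H^K_*(\Gr)=A^W$. Then $R$ is free over $S^W$ and $A=R\otimes_{S^W}S$. Localization embeds $A$ in $\Frac(S)[\Lambda]$, the fixed point $\lambda$ having class $e^\lambda$. For dominant $\nu$, let $\Gr^{\le\nu}$ be the union of the $G[[z]]$-orbits of the $\lambda\in\conv(W\nu)$. Schubert classes are triangular with respect to the $e^\lambda$. So an element of $R$ comes from $\Gr^{\le\nu}$ exactly when its exponents lie in $\conv(W\nu)$.

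We use the following facts.
\begin{enumerate}
\item[(J1)] $J=\mathrm{Spec}\,R$, and $J$ is smooth over $\fc$. The $e^\lambda$ define the canonical homomorphism $J\times_\fc\ft_\C\to T^\vee\times\ft_\C$, an isomorphism over the regular elements. The canonical symplectic form of $T^\vee\times\ft_\C$ induces a symplectic form $\omega$ on all of $J$ \cite{BFM,YZ,BFN}.
\item[(J2)] For any $\fc$-scheme $U$, the map $J(U)\to T^\vee(U\times_\fc\ft_\C)$ is injective \cite[\S2.4]{Ng}.
\item[(J3)] For a Levi subgroup $L$, let $\fc_L^\circ\subset\ft_\C/W_L$ be the set where no root outside $L$ vanishes. It is \'etale over $\fc$. Over it, $J$ agrees with the scheme $J_L$ attached to $L$, by the localization theorem.
\end{enumerate}
For $\xi\in\ft^*$ and $f=\sum f_\lambda e^\lambda$, put $\deg_\xi f=\max\{\xi(\lambda)\mid f_\lambda\neq0\}$. We extend this to fractions in the usual way.

\subsection{Compactification}\label{sec:compact}

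Fix a smooth projective fan in $\ft^*$ which refines the Weyl chambers and satisfies:
\begin{enumerate}
\item[(F1)] It is invariant under $W\times\{\pm1\}$, and an element of this group preserving a cone fixes it pointwise.
\item[(F2)] Each $\fz_L$ has a basis of elements of $\Lambda$ which do not change sign on any cone.
\end{enumerate}
To obtain one, take an invariant hyperplane arrangement satisfying (F2), resolve it equivariantly \cite{CHS}, and subdivide barycentrically. Let $\Xi$ be the set of primitive generators of the dominant rays.

Let $\overline{G^\vee}$ be the associated toroidal compactification \cite[\S6.2]{BK}, and let $\pi:\bJ\to\fc$ be the closure of $J$ in $\overline{G^\vee}\times\fc$. The same construction with the wonderful compactification of $G^\vee_{\rm ad}$ gives a variety $\bZ$ and a map $\phi:\bJ\to\bZ$. Both $J$ and $\C^\times$ act on these varieties.

\begin{lm}\label{lm:Jbar}
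\begin{enumerate}
\item[(i)] $\bJ$ is smooth, and its boundary $D=\sum_{\xi\in\Xi}D_\xi$ has simple normal crossings. The order of pole along $D_\xi$ is $\deg_\xi$.
\item[(ii)] $\pi$ is flat and projective, and $D$ meets each fiber in dimension $r-1$.
\item[(iii)] $R^i\phi_*\cO(\sum\lfloor\xi(\nu)\rfloor D_\xi)=0$ for $i>0$ and rational $\nu\in\ft$.
\item[(iv)] Over $\fc^\circ_L$, the variety $\bJ$ agrees with $\bJ_L$, formed with the same fan.
\end{enumerate}
\end{lm}

\begin{proof}
By \cite[\S3]{Ba}, $\bZ$ is smooth and transverse to the boundary orbits of the wonderful compactification. Let $X_+$ be the toric variety of the dominant cones. Locally, $\overline{G^\vee}\to\overline{G^\vee_{\rm ad}}$ is the product of $X_+\to\mathbb{A}^l$ with an affine space. So $\phi$ is locally a smooth base change of $X_+\to\mathbb{A}^l$. This gives smoothness and normal crossings. It also gives (iii), by Demazure vanishing for $\mathbb{Q}$-divisors \cite[\S9.3]{CLS}.

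We recall the fibers of $\bZ$ from \cite[\S\S2--3]{Ba}. A point over the regular element $x$, in an orbit of codimension $k$, determines two parabolic subalgebras containing $x$. There are finitely many of these. Once they are fixed, the point ranges over a coset of a regular centralizer in an adjoint Levi quotient of rank $l-k$. Hence a boundary stratum of $\bJ$ of codimension $c$ meets each fiber in dimension at most $r-c$. This proves (ii), and shows that every component of $D$ dominates $\fc$. Over regular elements of $\ft_\C$, the fiber of $\bJ$ is the toric variety of the fan. This identifies the components of $D$ and their valuations.

In (iv), both varieties are normal, have the same interior, and have the same boundary valuations. A $W$-invariant polytope with the given normal fan defines a relatively ample boundary divisor on each. So they are Proj of the same graded ring.
\end{proof}

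The form $\omega$ has weight one. It is a nondegenerate logarithmic form at the generic points of $D$, hence everywhere on $\bJ$. Let $\mathrm{vol}$ be a constant volume form on the affine space $\fc$; it has weight $N+r$. Up to a constant,
\begin{equation}\label{eq:theta}
\theta:=\omega^r/\pi^*\mathrm{vol}=\Delta^{-1}\,d\log e^{\lambda_1}\wedge\dots\wedge d\log e^{\lambda_r}
\end{equation}
for a basis $\lambda_i$ of $\Lambda$. In particular the relative dualizing sheaf of $\pi$ is $\cO(-D)\{-N\}$.

\subsection{Filtered sheaves}

For $h\in\mathbb{R}^\Xi$ put $\cO^{\le h}=\cO(\sum\lfloor h_\xi\rfloor D_\xi)$, and let $\cR=\bigoplus_h\cO^{\le h}$. This is a sheaf of graded algebras on $\bJ$. We regard $\nu\in\ft$ as the index $(\xi(\nu))_\xi$, and a real number as a constant index. The line bundle $\cO^{\le\nu_0}$ is the pullback of the hyperplane bundle on $\bZ\subset\mathbb{P}(\mathrm{End}\,V_{\nu_0})\times\fc$, where $V_{\nu_0}$ is the irreducible $G^\vee$-module of highest weight $\nu_0$.

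For $a\in\ft$, let $\cE_a^{\le h}$ be the sheaf of sections $f$ of $\cO_J\otimes_{S^W}S$ such that, along each $D_\xi$,
$$\deg_\xi(wf)+\xi(wa)\le h_\xi\qquad\text{for all }w\in W.$$
Put $\cE_a=\bigoplus_h\cE_a^{\le h}$. There are isomorphisms
\begin{equation}\label{eq:equiv}
e^{-\lambda}:\cE_a\to\cE_{a+\lambda},\qquad w:\cE_a\to\cE_{wa}.
\end{equation}

\begin{pro}\label{pro:free}
For $a\in\fa$, the $\cR$-module $\cE_a$ has a filtration with quotients $\bigoplus_h\cO^{\le h-wa}\{\ell(w)\}$, one for each $w\in W$. In particular $\cE_a$ is a locally free graded $\cR$-module for every $a\in\ft$.
\end{pro}

The proof is given in Section \ref{sec:free}. For $\ba\in\ft^m$ let $\cE_\ba=\cE_{a_1}\otimes_\cR\dots\otimes_\cR\cE_{a_m}$. Its components $\cE_\ba^{\le h}$ are vector bundles extending $\cO_J\otimes S_m$. A section $f$ has branches $f_\bw$, defined by $(f_1\otimes\dots\otimes f_m)_\bw=\prod w_i(f_i)$. A vector bundle is determined in codimension one, so $\cE_\ba^{\le h}$ is cut out by
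\begin{equation}\label{eq:branches}
\deg_\xi f_\bw+\xi(\bw\ba)\le h_\xi\qquad(\bw\in W^m).
\end{equation}
A superscript $<$ means that the inequalities are strict; for example $\cO^{<0}=\cO(-D)$. The ideal $\cR^<$ is an increasing union of shifts of $\cR$. It is flat, $\cR^<\otimes\cR^<=\cR^<$, and $\cE_\ba^<=\cR^<\otimes\cE_\ba$.

The $S^W$-valued pairing $\langle f,f'\rangle=\sum_w w(ff'/\Delta)$ on $S$ is perfect. Checking again in codimension one, we see that it induces, up to a shift of weights,
\begin{equation}\label{eq:dual}
(\cE_\ba^{\le h})^\vee\cong\cE_{-\ba}^{<1-h}.
\end{equation}

\section{The Fixed Locus of Inversion}

Inversion on $J$ extends to an involution $\iota$ of $\bJ$. It satisfies $\iota^*\omega=-\omega$ and $\iota D_\xi=D_{-w_0\xi}$, where $w_0\in W$ is the longest element. The scheme $Y=J^\iota$ is \'etale over $\fc$. Over a point of $\ft_\C$ with centralizer $L$, the fiber of $J$ is the product of the center of $L^\vee$ and a unipotent group. This gives \eqref{eq:Ys}.

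The closure $\bY$ is a union of components of $\bJ^\iota$, so it is smooth. By (F1), every $D_\xi$ through a point of $\bY$ is $\iota$-stable. Choose its local equation to be an eigenfunction of $\iota$. The eigenvalue is $1$, since otherwise the equation would vanish on $\bY$. Hence $\bY$ is transverse to the strata of $D$.

It follows that $\bY$ is Lagrangian in the logarithmic sense, so its conormal bundle is $\cN^*\cong T_{\bY}(-\log D_Y)\{1\}$. The divisor of $\mathrm{vol}$ as a logarithmic form on $\bY$ is $\kappa$. Therefore the section $\theta^{-1}$ of $\det\cN$ has divisor $\kappa$, and
\begin{equation}\label{eq:conormal}
\Lambda^{r-p}\cN^*\cong\Omega^p_{\bY}(\log D_Y)(-\kappa)\{-N-p\}.
\end{equation}

The next lemma is a graded form of a theorem of Arinkin, C\u{a}ld\u{a}raru and Hablicsek \cite{ACH}. Put $\cR_Y=\cR\otimes\cO_{\bY}$.

\begin{lm}\label{lm:formal}
For flat graded $\C^\times$-equivariant $\cR_Y$-modules $M,M'$, there is an equivariant isomorphism
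$$M\otimes^{\mathbf L}_\cR M'\cong\bigoplus_p M\otimes_{\cR_Y}M'\otimes\Lambda^p\cN^*[p].$$
\end{lm}

\begin{proof}
We may remove the $D_\xi$ that are not $\iota$-stable, so that $\iota$ preserves the grading. Let $\cR'$ be the restriction of $\cR$ to the first infinitesimal neighborhood of $\bY$. The eigenspaces of $\iota$ split it as the square-zero extension $\cR_Y\oplus(\cR_Y\otimes\cN^*)$. The normalized bar complex over $\cR_Y$ then has zero differential, and gives
$$M\otimes^{\mathbf L}_{\cR'}M'=\bigoplus_pM\otimes(\cN^*)^{\otimes p}\otimes M'[p].$$
Map $M\otimes^{\mathbf L}_\cR M'$ to this, and project to exterior powers. By a local Koszul resolution, the first map is antisymmetrization $\Lambda^p\cN^*\to(\cN^*)^{\otimes p}$ on homology. So the composite is a quasi-isomorphism.
\end{proof}

\section{Reduction}

Here we deduce Theorem \ref{thm:main} from Theorems \ref{thm:sphere} and \ref{thm:cap} below, which concern the sphere and a single M\"obius band.

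\subsection{Framed bundles}

Fix distinct $p_1,\dots,p_m\in\C\subset\mathbb{P}^1$ and put $z_i=z-p_i$. Let $\cB$ be the stack of $G$-bundles on $\mathbb{P}^1$ with frames $e_i$ on the formal discs at the $p_i$, modulo $T_\C^m$. Truncating the frames to finite order does not change cohomology. The group $(\Lambda\rtimes W)^m$ acts by regluing. Since bundles are trivial away from $\infty$,
\begin{equation}\label{eq:HB}
H^*(\cB)=H^*_K(\Gr\times(K/T)^m)=\Hom_{S^W}(R,S_m).
\end{equation}
A class $c$ is determined by its values $c(\lambda,\bw)\in S$ at the $T$-fixed points. These are the \emph{split bundles}, of degree $\lambda$ and with frames twisted by the $w_i$.

For rational $\ba$, replacing $e_i$ by $e_iz_i^{a_i}$ turns $E\in\cB$ into an orbifold bundle $E(\ba)$, that is, an equivariant bundle on a Galois cover of $\mathbb{P}^1$. A Borel reduction $\beta$ of $E$ gives one of $E(\ba)$, whose orbifold degree we call $\deg_\ba\beta\in\ft$. If $\ba\in\fa^m$ and $\beta(p_i)$ lies in the cell $B^-w_i^{-1}B/B$, of codimension $\ell(w_i)$, then
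\begin{equation}\label{eq:pardeg}
\deg_\ba\beta=\deg\beta-\bw\ba .
\end{equation}
So $\deg_\ba\beta$ extends continuously to real $\ba$. For dominant $\nu$ put
$$\cB_\ba^{\le\nu}=\{E\mid \xi(\deg_\ba\beta)\le\xi(\nu)\text{ for all $\beta$ and all }\xi\in\Xi\},\qquad\cB_\ba=\cB_\ba^{\le0}.$$

The hyperplanes $\alpha(a_i)\in\Z$ and $\xi(\bw\ba)\in\Z$ cut $\ft^m$ into rational \emph{cells}. Both $\cB_\ba$ and $\cE_\ba^{<0}$ depend only on the cell of $\ba$. For $\ba'$ near $\ba$ we have
\begin{equation}\label{eq:incl}
\cB_{\ba'}\subset\cB_\ba,\qquad\cE_\ba^{<0}\subset\cE_{\ba'}^{<0}.
\end{equation}

Let
$$M_\ba=\Bigl\{(k_iT)\in(K/T)^m\Bigm|\prod_ik_i\exp(a_i)k_i^{-1}=1\Bigr\}.$$
A point of $M_\ba$ gives a flat $K$-bundle on the punctured sphere, with a flat frame of monodromy $\exp(a_i)$ near $p_i$, defined up to $T$. Multiplying this frame by $z_i^{-a_i}$ makes it single-valued, and we get a point of $\cB$ depending continuously on $(k_i,\ba)$. This point lies in $\cB_\ba$. Indeed $\xi(\deg_\ba\beta)$ is the parabolic degree of a line subbundle of a flat unitary bundle, so it is nonpositive \cite{MS}.

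\begin{lm}\label{lm:AB}
Let $\ba$ be rational.
\begin{enumerate}
\item[(i)] The stratification of $\cB$ by the Harder-Narasimhan type of $E(\ba)$ is perfect, and $\cB_\ba^{\le\nu}$ is the union of the strata with type in $\conv(W\nu)$. In particular $H^*(\cB)\to H^*(\cB_\ba^{\le\nu})$ is onto.
\item[(ii)] The map $H^*(\cB_\ba)\to H_K^*(M_\ba)$ is an isomorphism.
\end{enumerate}
\end{lm}

\begin{proof}
This is the theory of \cite[\S10]{AB}, applied to invariant connections on the Galois cover as in \cite{TW}. The canonical reduction is unique, hence invariant. Its type bounds the degree of every Borel reduction, and it can be refined to a Borel reduction. This describes $\cB_\ba^{\le\nu}$. The center of the Levi subgroup has no fixed vectors in the normal bundle of a stratum. So the Euler class is not a zero divisor, which gives perfection.

The Yang-Mills flow commutes with the Galois group, so it retracts the invariant semistable connections onto the invariant flat ones \cite{Da,Ra}. The choices of the $i$th frame form $Z_K(\exp a_i)/T$ on the unitary side. On the holomorphic side they form $P/T_\C$, where $P$ is a pro-unipotent extension of $Z_G(\exp a_i)$. These spaces are homotopy equivalent, and (ii) follows.
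\end{proof}

\begin{lm}\label{lm:cells}
The groups $H^*_K(M_\ba)$ form a local system on each cell.
\end{lm}

\begin{proof}
Write $c_i=k_i\exp(a_i)k_i^{-1}$. Let $F_\ba$ be the squared distance from $c_1\cdots c_m$ to $1$, as a function on $(K/T)^m$. Consider a critical point with $c_1\cdots c_m=\exp\zeta$ and $\zeta$ small. Varying $c_1,c_2,\dots$ in turn shows that each $c_i$ lies in the centralizer $L$ of $\zeta$. After conjugation, $\zeta$ is dominant and is the projection to $\fz_L$ of some $\bw\ba-\lambda$.

The elements of $\Xi$ in $\fz_L^*$ span that space. So each such projection vanishes either everywhere or nowhere on a cell. Locally on the cell there is therefore an $\epsilon>0$ such that no $F_\ba$ has a critical value in $(0,\epsilon]$. The sets $\{F_\ba\le\epsilon\}$ form an equivariant fiber bundle, and restriction from each of them to $M_\ba=F_\ba^{-1}(0)$ is an isomorphism on cohomology.
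\end{proof}

\subsection{Reduction to the sphere}

Let $\tilde X\to T^m$ be the family with fiber $M_{2\ba}$ over $\exp\ba$. Choose a $W^m$-invariant rational triangulation of $T^m$ such that $2\ba$ stays in one cell on each lifted open simplex $\sigma$. We write $\cB_{2\sigma}$ for the corresponding stack. The lifts are identified by the action of $\Lambda^m$.

\begin{pro}\label{pro:degen}
Let $C^{\bullet}_j$ be the simplicial cochain complex with terms $C^k_j=\bigoplus_{\dim\sigma=k}H^{2j}(\cB_{2\sigma})$. Then, compatibly with the action of $S^W$,
$$H^n_K(X)\cong\bigoplus_{k+2j=n}H^k(C_j^\bullet)^{W^m}.$$
\end{pro}

\begin{proof}
Setting $x_i=k_i\exp(a_i)k_i^{-1}$ gives a proper map $\tilde X/W^m\to X$. Its fiber is the product of the spaces of maximal tori of the groups $Z_K(x_i)^\circ$, which is rationally acyclic. So $H^*_K(X)=H^*_K(\tilde X)^{W^m}$.

Let $\tilde X_\sigma$ be the preimage of the open star of $\sigma$. By \eqref{eq:incl} we have compatible maps $[\tilde X_\sigma/K]\to\cB_{2\sigma}$. They induce isomorphisms on cohomology, by Lemma \ref{lm:cells} and by Lemma \ref{lm:AB}(ii) at a rational point of $\sigma$. Hence the Mayer-Vietoris spectral sequence for the stars of vertices is the spectral sequence of the semi-simplicial stack $k\mapsto\coprod_{\dim\sigma=k}\cB_{2\sigma}$. We truncate the frames to an order growing quickly with $k$, so that these are algebraic stacks of finite type with algebraic face maps.

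The spectral sequence is thus one of mixed Hodge structures \cite{De}. By \eqref{eq:HB} and Lemma \ref{lm:AB}(i), its odd rows vanish and row $2j$ has type $(j,j)$. So it degenerates at $E_2$. The subspaces $F^j\cap W_{2j}$ of the Hodge and weight filtrations split the resulting filtration on $H^*_K(\tilde X)$. This splitting is $S^W$-linear, because $S^W$ acts by characteristic classes of the fiber at $\infty$. Averaging makes it $W^m$-equivariant.
\end{proof}

\subsection{Reduction to coherent sheaves}

The following is proved in Section \ref{sec:sphere}.

\begin{thm}\label{thm:sphere}
For rational $\ba$ we have $H^i(\bJ,\cE_\ba^{<0})=0$ for $i\neq r$, and
$$H^r(\bJ,\cE_\ba^{<0})\{-N\}\cong H^*(\cB_\ba)\cong H_K^*(M_\ba)$$
as graded $S^W$-modules. The first isomorphism commutes with the inclusions \eqref{eq:incl} and with $(\Lambda\rtimes W)^m$.
\end{thm}

The inequalities defining $\cE_{2a}^<$ are open in $a$. So these modules are the stalks of a subsheaf of a constant sheaf on $\ft$. By \eqref{eq:equiv} it descends to a $W$-equivariant sheaf $\cF$ on $T$, with values in flat graded $\cR$-modules. Define an invertible graded $\cR_Y$-module $\cL$ by
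$$\cL^{\le h}=\cO_{\bY}\Bigl(\Bigl\lfloor\tfrac12\kappa+\sum h_\xi D_\xi|_{\bY}\Bigr\rfloor\Bigr),$$
and put $\cL^<=\cR^<\otimes\cL$. In Section \ref{sec:cap} we prove:

\begin{thm}\label{thm:cap}
$R\Gamma(T,\cF)^W\cong\cL^<\{N\}[-r]$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The sheaf $\cF^{\boxtimes m}$ on $T^m$ has stalks $\cE_{2\ba}^<$. Let $\mathbb{E}$ be the component $h=0$ of $R\Gamma(T^m,\cF^{\boxtimes m})^{W^m}$. It is the invariant part of the simplicial cochain complex with coefficients $\cE_{2\sigma}^{<0}$. By Theorem \ref{thm:sphere},
$$H^k(C_j^\bullet)^{W^m}=\mathbb{H}^{k+r}(\bJ,\mathbb{E})_{j+N}.$$
By the K\"unneth formula and Theorem \ref{thm:cap}, $\mathbb{E}$ is also the component $h=0$ of the $m$th derived tensor power of $\cL^<\{N\}[-r]$ over $\cR$. Lemma \ref{lm:formal} and \eqref{eq:conormal} give
\begin{align*}
\mathbb{E}&\cong\bigoplus_p\Lambda^{gr-p}\bigl((\cN^*)^{\oplus g}\bigr)\bigl(\lceil\tfrac m2\kappa\rceil-D_Y\bigr)\{mN\}[gr-p-mr]\\
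&\cong\bigoplus_p\cW^p\{N-p\}[-r-p],
\end{align*}
since $\frac m2-g=\frac\chi2$. Thus $H^i(\bY,\cW^p)_j$ appears in $H^{i+p}(C^\bullet_{j-p})$. By Proposition \ref{pro:degen} it contributes in degree $i-p+2j$.
\end{proof}

\section{Local Freeness}\label{sec:free}

Let $\mathsf f$ be the nilpotent element of the Kostant slice, and $\bZ_0$ the fiber over it. The group $\exp(\C\mathsf f)$ has exactly one fixed point $y_0$ in $\bZ_0$. Indeed, on each coset described in the proof of Lemma \ref{lm:Jbar}, it acts by translation by regular unipotent elements of the adjoint Levi quotient. So a fixed point lies in the closed orbit. That orbit meets $\bZ_0$ in one point, because $\mathsf f$ lies in a unique Borel subalgebra. It follows that $y_0=\lim_{u\to\infty}\exp(u\mathsf f)$.

\begin{proof}[Proof of Proposition \ref{pro:free}]
\emph{Step 1.} Let $\partial_w$ be the divided difference operators on $S$, extended $\cO_J$-linearly. Filter $\cO_J\otimes S$ by the submodules $F_k$ generated by polynomials of degree at most $k$. The $\partial_w$ with $\ell(w)=k$ identify $F_k/F_{k-1}$ with a sum of copies of $\cO_J\{k\}$.

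The operator $\partial_w$ is a $\Frac(S)$-linear combination of the $v\le w$ in $W$. For these, $\xi(va)\geq\xi(wa)$, because $\xi$ and $a$ are dominant. We obtain injections
\begin{equation}\label{eq:gr}
\mathrm{gr}_k\,\cE_a^{\le h}\longrightarrow\bigoplus_{\ell(w)=k}\cO^{\le h-wa}\{k\}.
\end{equation}
It remains to show that they are onto.

\emph{Step 2.} Use the Iwahori subgroup for which the orbit of a dominant $\lambda$ is open in its $G[[z]]$-orbit. The Bruhat order on $\Lambda$ is generated by the relations $s\lambda<\lambda$, where $s$ is the reflection in an affine root hyperplane separating $\lambda$ from $-\fa$. For such $s$, the point $s\lambda+a$ lies between $\lambda+a$ and its image under the linear part of $s$. So $\lambda'\le\lambda$ implies $\lambda'+a\in\conv(W(\lambda+a))$.

Let $b_w\in A$ be the Schubert class of $w^{-1}\nu_0$. As $\nu_0+wa$ is dominant, $b_w$ is a section of $\cE_a^{\le\nu_0+wa}$. Its variety has codimension $\ell(w)$ in that of $b_1\in R$. A simple divided difference $\partial_s$ takes the Schubert class of $\lambda$ to that of $s\lambda$, up to sign, if $s\lambda>\lambda$, and to zero otherwise. Hence
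$$\partial_vb_w=\pm\delta_{vw}\,b_1\qquad\text{for }\ell(v)\geq\ell(w).$$
The sections $b_w/b_1$ show that \eqref{eq:gr} is onto wherever $b_1$ generates $\cO^{\le\nu_0}$.

\emph{Step 3.} The class $b_1$ spans the part of $H_*^K(\Gr^{\le\nu_0})$ of weight $-\dim\Gr^{\le\nu_0}$. The matrix coefficient of $V_{\nu_0}$ from the highest to the lowest weight vector has this weight, and its exponents lie in $\conv(W\nu_0)$. So it is a multiple of $b_1$. As a section of the hyperplane bundle it is nonzero at $y_0$, which is represented by the highest nonzero power of $\mathsf f$. Thus \eqref{eq:gr} is onto along $\phi^{-1}(y_0)$.

Translation by an \'etale local section of $J$ commutes with $S$ and $W$, and multiplies each $e^\lambda$ by a unit from the base. So the support of the cokernel of \eqref{eq:gr} is stable under $J$, and also under $\C^\times$. If it were nonempty it would meet $\pi^{-1}(0)$, by properness. By Borel's fixed point theorem its image in $\bZ_0$ would contain $y_0$. This is a contradiction.
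\end{proof}

\section{Bundles on the Sphere}\label{sec:sphere}

In this section $\ba$ and $\nu$ are rational, and we allow $m=0$. Put
$$Q_\ba(\nu)=R\Gamma(\bJ,\cE_\ba^{<-\nu})\{-N\}[r],\qquad\cV(\nu)=(\cE_\ba^{<1-\nu})^\vee.$$
The complex $Q_\ba(\nu)$ has no cohomology in positive degrees, since the fibers of $\pi$ have dimension $r$. By \eqref{eq:dual}, $\cV(\nu)$ is $\cE_{-\ba}^{\le\nu}$ up to a shift of weights. Relative duality gives
\begin{equation}\label{eq:serre}
Q_\ba(\nu)=R\Hom_{S^W}\bigl(R\Gamma(\cV(\nu)),S^W\bigr).
\end{equation}

\subsection{Vanishing}

\begin{lm}\label{lm:van}
$Q_\ba(0)$ is concentrated in degree zero. So is $Q_\ba(\nu+n\nu_0)$ for $n\gg0$.
\end{lm}

\begin{proof}
By Proposition \ref{pro:free} and Lemma \ref{lm:Jbar}(iii), $\cV(\nu)$ has no higher direct images under $\phi$. Serre vanishing on $\bZ$ shows that $\cV(\nu+n\nu_0)$ has no higher cohomology for $n\gg0$. Since $\pi$ is flat, its module of sections is then free and commutes with base change. This proves the second claim.

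The fibers of $\bZ\to\fc$ have dimension $l$, so $H^i(\cV(0))=0$ for $i>l$. We apply this to Levi subgroups. Over $\fc_L^\circ$, the module $\cE_a$ is the sum over $w\in W_L\backslash W$ of the modules $\cE_{wa}$ attached to $L$. So $H^i(\cV(0))$ vanishes near each point of $\fc$ whose centralizer has semisimple rank less than $i$. Its support therefore has codimension at least $i$, and $\mathrm{Ext}^k(H^i(\cV(0)),S^W)=0$ for $k<i$. By \eqref{eq:serre}, $Q_\ba(0)$ has no cohomology in negative degrees.
\end{proof}

\subsection{Poincar\'e series}

The next lemma is the inversion argument of \cite{LR}, with Arthur's truncation parameter \cite{Ar}.

\begin{lm}\label{lm:series}
There is a function $\psi:\ft\to\Z((q))$, independent of $m$, such that
$$\ch H^*(\cB_\ba^{\le\nu})=\sum_{\bw\in W^m}q^{\ell(\bw)}\psi(\nu+\bw\ba)$$
for $\ba\in\fa^m$ and dominant $\nu$. For any $\nu$, the sequence $n\mapsto\psi(\nu+n\nu_0)$ is a finite linear combination of sequences $q^{kn}$.
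\end{lm}

\begin{proof}
For a set $I$ of simple roots, let $P_I$ be the standard parabolic whose Levi subgroup $L_I$ omits exactly the simple roots in $I$. Consider the stacks $\mathcal C$ of framed bundles with a $P_I$-reduction of fixed degree $d\in\pi_1(L_I)$ and fixed positions $W_{L_I}w_i$ at the $p_i$. The orbifold degree $\mu$ is the projection of $d-\bw\ba$ to $\fz_{L_I}$. Let $v_I(\mu)$ be the sum of $q^{\dim\cB-\dim\mathcal C}\ch H^*(\mathcal C)$ over the $\mathcal C$ of orbifold degree $\mu$. Define $v_I^{ss}(\mu)$ in the same way, using the open substacks where the Levi quotient is semistable.

Passing to the Levi quotient preserves cohomology. So Lemma \ref{lm:AB}(i) for $L_I$ gives $v_I(\mu)=\sum v^{ss}_{I'}(\mu')$. This sum is over $I'\supset I$ and over $\mu'$ projecting to $\mu$ with $\alpha(\mu')>0$ for $\alpha\in I'\setminus I$. Let $\varpi_\alpha$ be the fundamental weights. Restricting to degrees with the same central component as $\nu$, we get
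\begin{multline}\label{eq:invert}
\sum_I(-1)^{|I|}\sum_{\substack{\varpi_\alpha(\mu-\nu)>0\\ \text{for all }\alpha\in I}}v_I(\mu)\\
=\sum_{I,\mu}v_I^{ss}(\mu)\prod_{\alpha\in I}\Bigl([\alpha(\mu)>0]-[\varpi_\alpha(\mu-\nu)>0]\Bigr),
\end{multline}
where brackets denote indicator functions.

Suppose that the product is nonzero. Write bars for projection to $\fz_{L_I}$. Then $y=\mu-\bar\nu=\sum_{\alpha\in I}\varpi_\alpha(y)\bar\alpha^\vee$. Let $y^+$ be the part of this sum with positive coefficients. The $\bar\alpha^\vee$ have pairwise nonpositive inner products, so $(y,y^+)\geq|y^+|^2$. Each $\alpha$ occurring in $y^+$ has $\alpha(\mu)\le0\le\alpha(\bar\nu)$, so $(y,y^+)\le0$. Hence $y^+=0$. Thus the product is the indicator function of the Harder-Narasimhan types in $\conv(W\nu)$, and \eqref{eq:invert} equals $\ch H^*(\cB_\ba^{\le\nu})$.

By Riemann-Roch and \eqref{eq:HB} for $L_I$, the contribution of $\mathcal C$ to $v_I(\mu)$ is
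$$\gamma_I\,q^{2\rho_I(d)}\prod_i\sum_{w\in W_{L_I}w_i}q^{\ell(w)}.$$
Here $2\rho_I$ is the sum of the positive roots outside $L_I$, and $\gamma_I\in\Z((q))$ depends only on $I$. The form $2\rho_I$ is a positive combination of the $\varpi_\alpha$, $\alpha\in I$, so all the sums above converge. Now put
$$\psi(\nu)=\sum_I(-1)^{|I|}\gamma_I\sum_dq^{2\rho_I(d)},$$
where $d$ has the central component of $\nu$ and $\varpi_\alpha(d-\nu)>0$ for $\alpha\in I$. The left side of \eqref{eq:invert} is the required sum. Adding $\nu_0$ to $\nu$ multiplies the term $I$ of $\psi$ by $q^{2\rho_I(\nu_0)}$.
\end{proof}

\subsection{Hecke operators}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
\emph{Step 1.} Let $\nu'=\nu+n\nu_0$ with $n\gg0$. By \eqref{eq:HB}, $H^*(\cB)$ is the $S^W$-dual of $\Gamma(J,\cV(\nu'))$. Consider the inclusion $\Gamma(\bJ,\cV(\nu'))\subset\Gamma(J,\cV(\nu'))$ of graded free modules. It remains injective at $0\in\fc$, because $\pi^{-1}(0)$ is Cohen-Macaulay and has no component in $D$. So it splits, and its dual is a surjection
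\begin{equation}\label{eq:surj}
H^*(\cB)\longrightarrow Q_\ba(\nu').
\end{equation}
By \eqref{eq:branches}, $\Gamma(\bJ,\cV(\nu'))\otimes\Frac(S)$ is spanned by the evaluations at the $(\lambda,\bw)$ with $\lambda-\bw\ba\in\conv(W\nu')$. These are the split bundles in $\cB_\ba^{\le\nu'}$. So the kernel of \eqref{eq:surj} consists of the classes vanishing on them, and \eqref{eq:surj} factors through a surjection
\begin{equation}\label{eq:large}
H^*(\cB_\ba^{\le\nu'})\longrightarrow Q_\ba(\nu').
\end{equation}

For $\nu=0$, compose \eqref{eq:surj} with the natural map to $Q_\ba(0)$. The result is a map $\tau_\ba:H^*(\cB)\to Q_\ba(0)$, independent of $n$. By naturality of \eqref{eq:serre}, the maps $\tau_\ba$ commute with \eqref{eq:incl} and with $W^m$. Translating $a_i$ by $\lambda'$ replaces $c(\lambda,\bw)$ by $c(\lambda-w_i\lambda',\bw)$. This is multiplication by $e^{-\lambda'}$ in the $i$th factor, so the $\tau_\ba$ commute with $\Lambda^m$ as well. It is therefore enough to show, for $\ba\in\fa^m$, that $\tau_\ba$ induces an isomorphism $H^*(\cB_\ba)\cong Q_\ba(0)$.

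\emph{Step 2.} Suppose that $m=0$. Each stratum is then a single split bundle, whose cohomology embeds in $S$. The Euler classes are not zero divisors, so a class vanishing on all strata is zero. Hence \eqref{eq:large} is bijective.

Let $\psi'(\nu)$ be the alternating sum of the Hilbert series of the cohomology of $Q(\nu)$, still with $m=0$. We have shown that $(\psi-\psi')(\nu+n\nu_0)=0$ for $n\gg0$. Let $\mathsf s$ be the shift in $n$. The Koszul complex on homogeneous generating sections of $\cO^{\le\nu_0}$ shows that $\psi'(\nu+n\nu_0)$ is killed by a product of operators $1-q^k\mathsf s$. The same holds for $\psi$, by Lemma \ref{lm:series}. Descending induction on $n$ gives $\psi(\nu)=\psi'(\nu)$ for all rational $\nu$.

For any $m$, Proposition \ref{pro:free} now shows that $Q_\ba(\nu)$ has Euler characteristic $\sum q^{\ell(\bw)}\psi(\nu+\bw\ba)$. By Lemmas \ref{lm:van} and \ref{lm:series}, the map \eqref{eq:large} is bijective, and
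\begin{equation}\label{eq:same}
\ch Q_\ba(0)=\ch H^*(\cB_\ba).
\end{equation}

\emph{Step 3.} Let $\nu=n\nu_0$ with $n\gg0$, and let $f=\sum f_{\lambda'}e^{\lambda'}\in H_*^K(\Gr^{\le\nu})$. The modifications at $\infty$ of type at most $\nu$ form a bundle over $\cB$ with fiber $\Gr^{\le\nu}$. Pull a class $c$ back using the modified bundle, and integrate it along the fiber against $f$. By localization the result $T_fc$ satisfies
$$(T_fc)(\lambda,\bw)=\sum_{\lambda'}f_{\lambda'}\,c(\lambda+\lambda',\bw).$$
So $T_f$ is the action of $f\in R$ on \eqref{eq:HB}. Such a modification raises $\xi(\deg_\ba\beta)$ by at most $\xi(\nu)$, and so takes $\cB_\ba$ into $\cB_\ba^{\le\nu}$. Hence $T_f$ induces a map
$$Q_\ba(\nu)=H^*(\cB_\ba^{\le\nu})\longrightarrow H^*(\cB_\ba).$$

Choose homogeneous sections $f_0=1,f_1,\dots,f_k$ generating $\cO^{\le\nu}$. The functor $H^r(\bJ,-)$ is right exact. So their Koszul complex gives, with suitable shifts of weights, an exact sequence
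$$\bigoplus_{i<j}Q_\ba(2\nu)\longrightarrow\bigoplus_iQ_\ba(\nu)\longrightarrow Q_\ba(0)\longrightarrow0.$$
Under the surjections \eqref{eq:surj}, the entries of the first map are induced by the $\pm T_{f_i}$. These operators commute. So $\sum T_{f_i}$ descends to a map $Q_\ba(0)\to H^*(\cB_\ba)$. Since $f_0=1$, its composite with $\tau_\ba$ is restriction. It is therefore onto, and by \eqref{eq:same} it is an isomorphism.
\end{proof}

\section{The M\"obius Band}\label{sec:cap}

We now prove Theorem \ref{thm:cap}. Let $\cF^h$ be the component of $\cF$ with stalks $\cE_{2a}^{<h}$, and put $\mathbb{F}^h=R\Gamma(T,\cF^h)$. A $W$-invariant triangulation represents $\mathbb{F}^h$ by a complex of sheaves on $\bJ\times_\fc\ft_\C$, in degrees $0,\dots,r$, which are locally free over $\bJ$.

\subsection{Support}

\begin{lm}\label{lm:support}
The support of the cohomology of $\mathbb{F}^h$ has dimension at most $r$, and meets the boundary in dimension at most $r-1$.
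\end{lm}

\begin{proof}
On an open subset of $\bJ\times_\fc\ft_\C$ where $e^\lambda$ is regular, we have $\cE_{2a}^{<h}\subset\cE_{2(a+u\lambda)}^{<h}$ for all $u\geq0$. For $0\le u\le1$ these inclusions form a homotopy, covering translation of $T$ by $u\lambda$, from the identity of $\cF^h$ to multiplication by $e^{2\lambda}$. So $e^{2\lambda}-1$ kills the cohomology of $\mathbb{F}^h$ on this open set.

Let $x\in\ft_\C$ have centralizer $L$, and let $\lambda_1,\dots,\lambda_k$ be a basis of $\fz_L$ as in (F2). Each $e^{\lambda_i}$ is a unit on $J_L$ whose zeros and poles in $\bJ_L$ are disjoint. By Lemma \ref{lm:Jbar}(iv), one of $e^{\pm\lambda_i}$ is regular at each point of the fiber over $x$. So in this fiber the support lies in the set where $e^{2\lambda_i}=1$ for all $i$.

The connected center of $L^\vee$ acts on the fiber and on its boundary. It rescales the $e^{\lambda_i}$ through an isogeny onto $(\C^\times)^k$. Hence that set has dimension at most $r-k$, and its boundary part has dimension at most $r-1-k$. The points $x$ with centralizer $L$ form a set of dimension $k$.
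\end{proof}

By the acyclicity lemma \cite{PS}, $\mathbb{F}^h$ has cohomology only in degree $r$. This cohomology has projective dimension at most $r$ over $\bJ$. So it is Cohen-Macaulay of pure dimension $r$, and has no associated point in $D$.

Over $J$, the sheaf $\cF^h$ is a local system on $T$ with fiber $A$ and monodromy $e^{2\lambda}$. Its top cohomology is $A/\mathfrak i$, twisted by the sign character of $W$, where $\mathfrak i$ is generated by the $e^{2\lambda}-1$. The anti-invariants of $A$ are $\Delta R$, and those of $\mathfrak i$ are $\Delta\langle\mathfrak i,S\rangle$. Since the pairing is perfect, $\langle\mathfrak i,S\rangle$ is the smallest ideal of $R$ whose extension contains $\mathfrak i$. By (J2) it is the ideal of $Y$. Thus
$$H^r(\mathbb{F}^h)^W\big|_J=\Delta\,\cO_Y=\cO_Y\{N\}.$$

It follows that $H^r(\mathbb{F}^h)^W$ is a maximal Cohen-Macaulay module of rank one on the smooth variety $\bY$. So it is a line bundle $\Delta\,\cO_{\bY}(\sum n_\delta\delta)$, where $\delta$ runs over the components of $D_Y$.

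If $\delta\subset D_\xi$, then $n_\delta$ depends only on $h_\xi$. It is nondecreasing, and it increases by one when $h_\xi$ does. It is left continuous, because cohomology on $T$ commutes with direct limits. Hence
\begin{equation}\label{eq:ndelta}
n_\delta(h_\xi)=\lceil h_\xi+c_\delta\rceil-1
\end{equation}
for a real number $c_\delta$. Write $\kappa=\sum k_\delta\delta$. Theorem \ref{thm:cap} now amounts to the statement $c_\delta=k_\delta/2$.

\subsection{Duality}

We work over the local ring $\cO$ of $\bJ$ at the generic point of $\delta\subset D_\xi$. The index $h$ is now a single real number.

\begin{lm}\label{lm:verdier}
For irrational $h$, the pairing $\langle\ ,\ \rangle$ identifies $R\mathcal{H}om(\cF^h,\cO)$ with the pullback of $\cF^{1-h}$ under $a\mapsto-a$.
\end{lm}

\begin{proof}
Fix $a$, and let $\Phi$ be the set of $\eta\in W\xi$ with $\eta(2a)\in h+\Z$. No nontrivial nonnegative integer combination of elements of $\Phi$ vanishes, since $h$ is irrational. So there is a vector $u$ with $\eta(u)<0$ for all $\eta\in\Phi$.

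On a small ball $U$ around $a$, the sheaf $\cF^h$ is contained in the constant sheaf $\cE_{2a}^{\le h}$. Its stalk at $a+b$ depends only on the subset $\{\eta\in\Phi\mid\eta(b)<0\}$, and it is all of $\cE_{2a}^{\le h}$ when this subset is $\Phi$. The quotient sheaf is therefore an iterated extension of constant sheaves on the cones belonging to proper subsets. Each of these cones meets a line parallel to $u$ in the empty set, a half-open interval or a closed half-line. So its compactly supported cohomology vanishes. Hence $R\Gamma_c(U,\cF^h)=\cE_{2a}^{\le h}[-r]$. The stalk of $R\mathcal{H}om(\cF^h,\cO)$ at $a$ is thus $(\cE_{2a}^{\le h})^\vee$, and \eqref{eq:dual} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cap}]
Let $h$ be irrational. By Lemma \ref{lm:verdier} and Poincar\'e-Verdier duality on $T$, we have $(\mathbb{F}^h)^\vee\cong\mathbb{F}^{1-h}[r]$. This is $W$-equivariant, since the pairing and the orientation of $T$ both transform by the sign character. Taking invariants gives
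$$H^r(\mathbb{F}^h)^W\otimes H^r(\mathbb{F}^{1-h})^W\cong\det\cN .$$

Over the regular elements of $\ft_\C$, and away from the boundary, both complexes are the Koszul complex on the $e^{2\lambda_i}-1$ for a basis $\lambda_i$ of $\Lambda$. There the duality is its usual self-duality, multiplied by $\Delta^{-1}$. By \eqref{eq:theta}, the section $\Delta\otimes\Delta$ therefore maps to a constant multiple of $\theta^{-1}$, which vanishes to order $k_\delta$ along $\delta$. So
$$n_\delta(h)+n_\delta(1-h)=k_\delta .$$
Integrating over $0\le h\le1$ and using \eqref{eq:ndelta}, we get $2c_\delta=k_\delta$.
\end{proof}

\section{Examples}

Let $\bY_s$ be the closure of $Y_s$, and put $V_s=\ft_\C/W_s$. This is the normalization of $\fc$ in $Y_s$, so there is a projective birational map $\bY_s\to V_s$.

\subsection{Semisimple rank at most two}

\begin{proof}[Proof of Corollary \ref{cor:two}]
Assume that $l\le2$. Then $\iota$ has finitely many fixed points in $\bZ_0$. In the interior, which is a unipotent group, it fixes only the identity. The boundary has dimension at most one. The group $\exp(\C\mathsf f)$ acts nontrivially on each boundary curve by Section \ref{sec:free}, and $\iota$ reverses this action, so $\iota$ fixes no such curve pointwise.

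By the $\C^\times$-action, $\bZ^\iota$ is then finite over $\fc$. So $Y_s\to\bZ$ extends to $V_s$. Suppose that $V_s$ is an affine space and $V_s\setminus Y_s$ is a union of coordinate hyperplanes. The local equations of the boundary of $\bZ$ pull back to monomials times units. By the local form of $\phi$, the map $\bY_s\to V_s$ is a toroidal modification. Both $\Omega^1(\log D_Y)$ and $\kappa$ are pulled back from $V_s$. By Demazure vanishing and duality, the derived direct image of $\cO(\lceil\frac\chi2\kappa\rceil-D_Y)$ is the corresponding line bundle on $V_s$. So we may compute on $V_s$, and the summand indexed by $s$ is free over $S^W$.

Its Poincar\'e series is a product over homogeneous coordinates. A coordinate of weight $d$ contributes
$$\frac{(1+t^{2d-1})^g}{1-t^{2d}},\qquad\frac{t^{2d\lceil g/2\rceil}(1+t^{-1})^g}{1-t^{2d}},\qquad\text{or}\qquad\frac{t^{2dg}(1+t^{-1})^g}{1-t^{2d}},$$
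according as its zero set is not in the boundary, is in the boundary with $k_\delta=1$, or is in the boundary with $k_\delta=2$. The element $s=1$ gives $Y_s=\fc$.

For $G_2$ there is one more class. Here $V_s$ has coordinates $y^2-3x^2$ and $x^2-3y^2$, for orthonormal coordinates $x,y$ on $\ft$. Both define boundary divisors with $k_\delta=2$.

For $Sp(2)$, with roots $\pm2x,\pm2y,\pm x\pm y$, there are two more classes. For $s=(-1,-1)$ the coordinates are $x^2+y^2$ and $x^2y^2$. Only the second defines a boundary divisor, and $k_\delta=1$. For $s=(1,-1)$ the coordinates are $y^2$ and $x^2-y^2$. They define boundary divisors with $k_\delta=1$ and $k_\delta=2$. Adding the products gives the stated formulas.
\end{proof}

The same rule gives the known series. For $SU(2)$, the nontrivial class has one boundary coordinate, with $d=2$ and $k_\delta=1$. Its contribution is $t^g(1+t)^g/(1-t^4)$ for even $g$ and $t^{g+2}(1+t)^g/(1-t^4)$ for odd $g$, as in \cite{B1}. For $SU(3)$, the nontrivial class has a coordinate with $d=1$ and a boundary coordinate with $d=2$ and $k_\delta=2$. Its contribution is $t^{3g}(1+t)^{2g}/((1-t^2)(1-t^4))$, as in \cite{HL2}.

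\subsection{The Klein bottle}

For a linear subspace $H\subset\ft_\C$, let $\Omega^p(H)$ be the space of polynomial $p$-forms on $H$.

\begin{cor}
Let $\Sigma$ be the Klein bottle and let $K$ be arbitrary. For each $s$, let $H_1,H_2,\dots$ be the hyperplanes removed in \eqref{eq:Ys}, and let $C_{s,p}^\bullet$ be the complex of alternating restrictions
$$\Omega^p(\ft_\C)\to\bigoplus_i\Omega^p(H_i)\to\bigoplus_{i<k}\Omega^p(H_i\cap H_k)\to\cdots .$$
Then
$$H^n_K(X)\cong\bigoplus_s\bigoplus_{i-p+2j=n}H^i(C^\bullet_{s,p})_j^{W_s}.$$
\end{cor}

\begin{proof}
Here $\chi=0$, so $\cW^p=\Omega^p_{\bY}(\log D_Y)(-D_Y)$. Its derived direct image on $V_s$ is the $p$th Du Bois complex of the pair $(V_s,V_s\setminus Y_s)$. Du Bois complexes commute with finite quotients \cite{DB}, so this is the $W_s$-invariant part of the Du Bois complex of $(\ft_\C,\bigcup H_i)$. The latter is computed by the cubical resolution of $\bigcup H_i$ by its intersections.
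\end{proof}

\end{document}
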